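# An optimal exponential lower bound for intuitionistic implicational logic

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct explicit intuitionistic implicational tautologies $\varphi$ whose dag-like natural deduction proofs and Frege proofs need $2^{\Omega(|\varphi|)}$ lines. This is optimal up to the constant in the exponent. The best previous bound was $2^{|\varphi|^{1/3-o(1)}}$. The main step is a $2^{\Omega(n)}$ lower bound on the monotone circuit size of an explicit $n$-variable function in NP, for which the best previous bound was $2^{n^{1/2-o(1)}}$.

## 1. Introduction

The size $|\varphi|$ of a formula is its number of occurrences of variables and connectives. We write $\mathrm{NM}_\to$ for Gordeev and Haeusler's dag-like natural deduction system for intuitionistic implicational logic, as presented by Jeřábek [12]. Its definition is recalled in Section 4.

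### Previous results

Hrubeš [10] proved the first exponential lower bound on the number of lines in intuitionistic Frege proofs. Jeřábek [11] extended it to implicational formulas. The main theorem of [12] gives explicit implicational tautologies that need $2^{\Omega(|\varphi|^{1/20})}$ lines in $\mathrm{NM}_\to$.

Section 4 of [12] explains how to reach $2^{|\varphi|^{1/3-o(1)}}$ using work of de Rezende and Vinyals [4]. To my knowledge, this is the best bound in the literature. The same section names $2^{\Omega(|\varphi|)}$ as the best bound one could hope for.

These arguments all reduce to monotone circuit lower bounds. The best such bound for an $n$-variable function in NP is $2^{n^{1/2-o(1)}}$, due to Cavalar, Kumar and Rossman [3]. The recent paper [2] records this as the state of the art and describes $2^{\Omega(n)}$ as a long-standing problem. Pitassi and Robere [14] obtained $2^{\Omega(n)}$ for monotone *formulas* and related models.

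### New results

**Theorem 1.** There are intuitionistic implicational tautologies $\tau_N$ of size $\Theta(N)$, constructible in time polynomial in $N$, such that every $\mathrm{NM}_\to$-proof of $\tau_N$ has $2^{\Omega(|\tau_N|)}$ lines. The same bound holds for intuitionistic Frege and extended Frege proofs, even if they use $\wedge,\vee,\bot$.

Conversely, every intuitionistic implicational tautology of size $n$ has an $\mathrm{NM}_\to$-proof with at most $n2^n$ lines.

Throughout, monotone circuits have binary AND and OR gates and may use the constants 0 and 1.

**Theorem 2.** There is an explicit family of monotone functions in NP whose $n$-variable members require monotone circuits with $2^{\Omega(n)}$ gates.

Both lower bounds follow from a general statement about bounded independence. Identify subsets of $[N]=\{1,\dots,N\}$ with vectors in $\{0,1\}^N$. Call a distribution *$(k,p)$-independent* if each bit equals 1 with probability $p$ and every set of at most $k$ bits is independent.

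**Theorem 3.** Let $0<p\le2^{-338}$, let $d\ge1$ be an integer, and let $\mu,\nu$ be $(10d,p)$-independent distributions on $\{0,1\}^N$. Suppose a monotone circuit $C$ satisfies
$$
\Pr_{x\sim\mu}[C(x)=1]\ge\tfrac12,\qquad
\Pr_{z\sim\nu}[C([N]\setminus z)=0]\ge\tfrac12 .
$$
Then $C$ has more than $2^{d-4}$ gates.

No attempt is made to optimize constants.

### Method and credits

Each gate determines a rectangle $X\times Z$, consisting of the sets $x$ it accepts and the sets $z$ whose complements it rejects. We assign an operator norm $\kappa(X,Z)$ to every rectangle. It is exponentially small at the inputs, bounded below by a constant at the output, and at most doubles at each gate.

The main new ingredient is a removal lemma (Lemma 8). It says that a doubling can be undone by deleting an exponentially small fraction of the rows and columns.

Charging a small error set to each gate goes back to Razborov [16]; we use it in the rectangle form of Garg, Göös, Kamath and Sokolov [6]. The definition of $\kappa$ uses low-degree truncations of planted distributions, as in pseudo-calibration [1]. Friedgut and Regev [5] proved a removal lemma for disjointness graphs by different methods.

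The hard function is a monotone constraint satisfaction function as in Göös and Pitassi [7], built from bounded independence as in Harnik and Raz [8]. The logical part combines the interpolation argument of [10, 12] with an encoding of quantifiers in the style of Statman [18].

## 2. Proof of Theorem 3

### 2.1 Preliminaries

Let $\mathcal X,\mathcal Z$ be the supports of $\mu,\nu$, and let $\mathbb E_x,\mathbb E_z$ denote expectations under these distributions. The hypotheses on $\mu$ and $\nu$ are identical, so everything in this subsection applies to both.

All Hilbert spaces $H$ are real and finite-dimensional, with norm $|\cdot|$. For $f:\mathcal X\to H$, put $\|f\|^2=\mathbb E_x|f(x)|^2$. A *polynomial* is a function $P:\{0,1\}^N\to H$, and its degree is that of its multilinear expansion.

Put
$$
q=\frac{1/3-p}{1-p}\in\Big[\frac14,\frac13\Big],\qquad
r=\frac{1-q}{2}\in\Big[\frac13,\frac38\Big],\qquad
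\rho=\frac{2p}{1-p}\le2^{-336}.
$$
For $x\subseteq[N]$, we use the following product measures on $\{0,1\}^N$.

- Under $\beta$, every bit is 1 with probability $1/3$.
- Under $\beta_x$, bits in $x$ are 1, and the others are 1 with probability $q$.
- Under $\gamma_x$, bits in $x$ are 0, and the others are 1 with probability $r$.

For a polynomial $P$, write
$$
\|P\|_k=(\mathbb E_\beta|P|^k)^{1/k},\qquad
[P]_x=(\mathbb E_{\gamma_x}|P|^2)^{1/2}.
$$

**Averaging.** We have $p+(1-p)q=(1-p)r=1/3$. Checking on monomials therefore gives
$$
\mathbb E_x\mathbb E_{\beta_x}P=\mathbb E_x\mathbb E_{\gamma_x}P=\mathbb E_\beta P
\qquad\text{if }\deg P\le10d. \tag{1}
$$

**A coupling.** Let $V$ be a uniformly random subset of $[N]$, independent of $a$. If $a\sim\beta_x$, then $V\setminus a\sim\gamma_x$.

If $a\sim\beta$ and $b=V\setminus a$, the pairs $(a_i,b_i)$ are independent and uniform on $\{(1,0),(0,1),(0,0)\}$. Hence in this case
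$$
(a,b)\text{ and }(b,a)\text{ have the same distribution.} \tag{2}
$$

**Hypercontractivity.** We use the following standard inequality [13, Theorem 10.21]. Suppose independent bits take each value with probability at least $\lambda$. Then, for $k>2$, the $L^k$ norm of a real polynomial of degree at most $d$ is at most $(\sqrt{k-1}\,\lambda^{1/k-1/2})^d$ times its $L^2$ norm.

Take $\lambda=1/4$ and ignore constant bits. For each $\pi\in\{\beta,\beta_x,\gamma_x\}$, we get
$$
(\mathbb E_\pi|P|^k)^{1/k}\le6^d(\mathbb E_\pi|P|^2)^{1/2}
\qquad\text{if }\deg P\le d,\ 2\le k\le10. \tag{3}
$$
This also holds for $H$-valued $P$: write $|P|^2=\sum_jP_j^2$ in an orthonormal basis and apply the triangle inequality in $L^{k/2}(\pi)$.

**Truncated densities.** The functions
$$
\chi_S(a)=\prod_{i\in S}\frac{3a_i-1}{\sqrt2}
$$
form an orthonormal basis of $L^2(\beta)$. Define
$$
m_S(x)=\mathbb E_{\beta_x}\chi_S=\prod_{i\in S}\frac{\sqrt2\,(x_i-p)}{1-p}.
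$$
For $f:\mathcal X\to H$, put
$$
\hat f(S)=\mathbb E_x[f(x)m_S(x)],\qquad
Lf=\sum_{|S|\le d}\hat f(S)\chi_S .
$$
For $g:\mathcal Z\to H$, define $\|g\|$, $\hat g$ and $Lg$ in the same way using $\nu$.

**Lemma 4.** Let $f:\mathcal X\to H$.

(a) We have $\sum_{|S|\le5d}\rho^{-|S|}|\hat f(S)|^2\le\|f\|^2$. In particular, $\|Lf\|_2\le\|f\|$.

(b) If $P$ is an $H$-valued polynomial of degree at most $5d$, then
$$
\Big|\mathbb E_\beta\langle Lf,P\rangle-\mathbb E_x\langle f(x),\mathbb E_{\beta_x}P\rangle\Big|
\le\rho^{d/2}\|f\|\,\|P\|_2 .
$$
The left side is zero if $\deg P\le d$.

*Proof.* Each $m_{\{i\}}$ has mean 0 and variance $\rho$ under $\mu$. By $10d$-wise independence, the functions $\rho^{-|S|/2}m_S$ with $|S|\le5d$ are orthonormal. Part (a) is Bessel's inequality.

For (b), write $P=\sum_{|S|\le5d}P_S\chi_S$. Up to sign, the difference equals
$$
\sum_{d<|S|\le5d}\langle\hat f(S),P_S\rangle .
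$$
Apply Cauchy–Schwarz and (a). ∎

### 2.2 A norm on rectangles

For $X\subseteq\mathcal X$ and $Z\subseteq\mathcal Z$, let $\kappa(X,Z)$ be the least $\kappa\ge0$ such that
$$
\mathbb E_x\big[1_X(x)[Lg]_x^2\big]\le\kappa^2\|g\|^2
\quad\text{for all real }g\text{ supported on }Z, \tag{4}
$$
$$
\mathbb E_z\big[1_Z(z)[Lf]_z^2\big]\le\kappa^2\|f\|^2
\quad\text{for all real }f\text{ supported on }X. \tag{5}
$$
Summing over coordinates shows that (4) and (5) then hold for functions with values in any Hilbert space.

**Lemma 5.**

(a) In each argument, $\kappa$ is monotone under inclusion and subadditive under unions. It vanishes if either argument is empty.

(b) If some $i\in[N]$ belongs to every $x\in X$ and every $z\in Z$, then $\kappa(X,Z)\le\rho^{d/2}$.

(c) We have $\kappa(X,Z)\ge\sqrt{\mu(X)\nu(Z)}-\sqrt\rho$.

*Proof.* (a) The best constant in (4) is the norm of a fixed linear operator
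$$
L^2(\nu)\longrightarrow\bigoplus_{x\in\mathcal X}L^2(\gamma_x),
$$
with the summands weighted by $\mu$, restricted to the columns in $Z$ and the blocks of rows in $X$. Such norms are monotone, and they are subadditive by the triangle inequality. The same applies to (5), and hence to the maximum of the two constants.

(b) Let $g$ be supported on $Z$. For $i\notin S$ we have $\hat g(S\cup\{i\})=\sqrt2\,\hat g(S)$. For $x\in X$, the function $\chi_{\{i\}}$ equals $-1/\sqrt2$ on the support of $\gamma_x$.

On that support, the terms of $Lg$ indexed by $S$ and $S\cup\{i\}$ therefore cancel whenever $i\notin S$ and $|S|<d$. What remains is
$$
R=\sum_{|S|=d,\ i\notin S}\hat g(S)\chi_S .
$$
By (1) and Lemma 4(a),
$$
\mathbb E_x\big[1_X(x)[Lg]_x^2\big]\le\mathbb E_x[R]_x^2=\|R\|_2^2\le\rho^d\|g\|^2 .
$$
The proof of (5) is symmetric.

(c) Assume $Z\ne\varnothing$ and take $g=1_Z$. Then $Lg=\nu(Z)+R$, where
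$$
\mathbb E_x[R]_x^2=\|R\|_2^2\le\rho\,\nu(Z)
$$
by (1) and Lemma 4(a). The triangle inequality and (4) give
$$
\kappa(X,Z)\sqrt{\nu(Z)}\ge\sqrt{\mu(X)}\,\nu(Z)-\sqrt{\rho\,\nu(Z)}.
$$
Divide by $\sqrt{\nu(Z)}$. ∎

### 2.3 The removal lemma

We first express $[Lg]_x$, up to a factor $2^{d/2}$, as the norm of an expectation under $\beta_x$. This will let us apply Lemma 4(b).

For a Hilbert space $H$, let $H^\sharp$ be the Hilbert space of functions $h:\{0,1\}^N\to H$ with $|h|^2=\mathbb E_V|h(V)|^2$. For an $H$-valued polynomial $G$, define the $H^\sharp$-valued polynomial
$$
G^\sharp(a)=\big(V\mapsto G(V\setminus a)\big).
$$
Its degree in $a$ is at most $\deg G$. The coupling in Section 2.1 gives
$$
\|G^\sharp\|_2=\|G\|_2,\qquad
\mathbb E_{\beta_x}|G^\sharp|^2=[G]_x^2. \tag{6}
$$
For $g:\mathcal Z\to H$, define $Tg:\mathcal X\to H^\sharp$ by
$$
Tg(x)=\mathbb E_{\beta_x}(Lg)^\sharp .
$$
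The map $T$ is linear and acts separately on each coordinate of $H$.

**Lemma 6.** For every $x\in\mathcal X$, we have $2^{-d/2}[Lg]_x\le|Tg(x)|\le[Lg]_x$.

*Proof.* On the support of $\gamma_x$, expand
$$
Lg(b)=\sum_{S\cap x=\varnothing,\ |S|\le d}c_S\prod_{i\in S}\frac{b_i-r}{\sqrt{r(1-r)}} .
$$
Then $[Lg]_x^2=\sum_S|c_S|^2$.

Let $a\sim\beta_x$ and $b=V\setminus a$. Given $V$, the bits $b_i$ are independent. For $i\notin x$, we have $\mathbb E[b_i-r\mid V]=r(2V_i-1)$. Hence
$$
|Tg(x)|^2=\sum_S\Big(\frac r{1-r}\Big)^{|S|}|c_S|^2 .
$$
Finally, $1/2\le r/(1-r)\le1$. ∎

Fix
$$
\varepsilon=2^{-49d},\qquad \tau=2^{-42d}.
$$
These choices satisfy
$$
\rho^{d/2}\le\tau^4,\qquad \varepsilon^2/\tau=\tau^{4/3}=2^{-56d}. \tag{7}
$$

For $f:\mathcal X\to H^\sharp$ and $g:\mathcal Z\to H$, write
$$
B(f,g)=\mathbb E_x\langle f(x),Tg(x)\rangle .
$$
If $\kappa(X,Z)\le\varepsilon$ and $f,g$ are supported on $X,Z$ respectively, then Lemma 6 and (4) give
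$$
|B(f,g)|\le\varepsilon\|f\|\,\|g\|. \tag{8}
$$
For pointwise bounded functions, the next lemma improves $\varepsilon$ to $38^d\varepsilon^{8/7}$.

**Lemma 7.** Suppose $\kappa(X,Z)\le\varepsilon$. Let $f:\mathcal X\to H^\sharp$ and $g:\mathcal Z\to H$ satisfy $|f|\le1_X$ and $|g|\le1_Z$ pointwise. Then
$$
B(f,g)\le38^d\,2^{-56d}.
$$

*Proof.* **Step 1: pointwise bounds.** Consider the map that sends $(\theta,\theta')\in[0,1]^{\mathcal X}\times[0,1]^{\mathcal Z}$ to the pair of functions
$$
x\mapsto\max\Big\{0,\,1-\frac{[L(\theta'g)]_x}{\tau}\Big\},\qquad
z\mapsto\max\Big\{0,\,1-\frac{[L(\theta f)]_z}{\tau}\Big\}.
$$
This is a continuous map of a finite-dimensional cube into itself. By Brouwer's theorem, it has a fixed point $(\theta,\theta')$. Put
$$
f'=\theta f,\qquad g'=\theta'g,\qquad F=Lf',\qquad G=Lg'.
$$
The fixed-point equations imply
$$
f'(x)\ne0\ \Longrightarrow\ [G]_x\le\tau,\qquad
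g'(z)\ne0\ \Longrightarrow\ [F]_z\le\tau. \tag{9}
$$

They also imply $|f(x)-f'(x)|\le1_X(x)[G]_x/\tau$. Thus (4) gives $\|f-f'\|\le\varepsilon/\tau$. Likewise, (5) gives $\|g-g'\|\le\varepsilon/\tau$. By (8),
$$
|B(f,g)-B(f',g')|\le|B(f-f',g)|+|B(f',g-g')|\le2\varepsilon^2/\tau. \tag{10}
$$

The polynomials $F,G,G^\sharp$ have degree at most $d$. By Lemma 4(a) and (6), their $L^2(\beta)$ norms are at most 1. By (3), their $L^{10}(\beta)$ norms are at most $6^d$. We next bound the mixed moments
$$
M_1=\mathbb E_\beta\big[|F|^2|G^\sharp|^4\big],\qquad
M_2=\mathbb E_\beta\big[|F|^4|G^\sharp|^2\big].
$$

**Step 2: the moment $M_1$.** Let $P=|G^\sharp|^4F$. Then $\deg P\le5d$ and $M_1=\mathbb E_\beta\langle Lf',P\rangle$. Hölder's inequality gives
$$
\|P\|_2\le\|G^\sharp\|_{10}^4\|F\|_{10}\le6^{5d}.
$$
If $f'(x)\ne0$, then Cauchy–Schwarz, (3), (6) and (9) give
$$
|\mathbb E_{\beta_x}P|
\le(\mathbb E_{\beta_x}|G^\sharp|^8)^{1/2}(\mathbb E_{\beta_x}|F|^2)^{1/2}
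\le(6^d\tau)^4(\mathbb E_{\beta_x}|F|^2)^{1/2}.
$$
By Jensen's inequality and (1), the last factor has mean at most $\|F\|_2\le1$ over $x\sim\mu$. Lemma 4(b) and (7) now yield
$$
M_1\le6^{4d}\tau^4+6^{5d}\rho^{d/2}\le6^{6d}\tau^4 .
$$

**Step 3: the moment $M_2$.** The function $a\mapsto|F(a)|^4$ is a real polynomial of degree at most $4d$. Hence so is
$$
R(b)=\mathbb E_V|F(V\setminus b)|^4 .
$$
By the symmetry (2),
$$
M_2=\mathbb E_{a\sim\beta,V}\big[|F(a)|^4|G(V\setminus a)|^2\big]
=\mathbb E_\beta\big[R\,|G|^2\big]
=\mathbb E_\beta\langle Lg',RG\rangle .
$$
The polynomial $RG$ has degree at most $5d$. Jensen's and Hölder's inequalities give
$$
\|RG\|_2^2\le\mathbb E_{b\sim\beta,V}\big[|F(V\setminus b)|^8|G(b)|^2\big]
\le\|F\|_{10}^8\|G\|_{10}^2\le6^{10d}.
$$
If $g'(z)\ne0$, then Jensen's inequality, the coupling, (3) and (9) give
$$
\mathbb E_{\beta_z}R^2\le\mathbb E_{\gamma_z}|F|^8\le(6^d\tau)^8 .
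$$
For such $z$, it follows that
$$
|\mathbb E_{\beta_z}RG|\le(6^d\tau)^4(\mathbb E_{\beta_z}|G|^2)^{1/2}.
$$
Apply Lemma 4(b) to $g'$ and average over $z$ as in Step 2. This gives $M_2\le6^{6d}\tau^4$.

**Step 4: conclusion.** Since $\deg G^\sharp\le d$, the exact case of Lemma 4(b) gives $B(f',g')=\mathbb E_\beta\langle F,G^\sharp\rangle$. By Jensen's inequality and Cauchy–Schwarz,
$$
B(f',g')\le\Big(\mathbb E_\beta\big[|F|^3|G^\sharp|^3\big]\Big)^{1/3}
\le(M_1M_2)^{1/6}\le36^d\tau^{4/3}.
$$
Together with (10) and (7), this yields
$$
B(f,g)\le(36^d+2)2^{-56d}\le38^d2^{-56d}.\qquad∎
$$

We now turn this estimate back into an operator norm bound. The argument is a greedy form of Grothendieck–Pietsch factorization.

**Lemma 8 (removal).** If $\kappa(X,Z)\le\varepsilon$, there are $X'\subseteq X$ and $Z'\subseteq Z$ such that
$$
\kappa(X',Z')\le\varepsilon/2,\qquad
\mu(X\setminus X')\le2^{2-d},\qquad
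\nu(Z\setminus Z')\le2^{2-d}.
$$

*Proof.* Put $\eta=2^{-d/2}\varepsilon/2$. We successively choose functions $f_j:\mathcal X\to\mathbb R^\sharp$ and $g_j:\mathcal Z\to\mathbb R$, supported on $X$ and $Z$.

The *load* of $x$ is $\sum_j|f_j(x)|^2$, and the load of $z$ is $\sum_jg_j(z)^2$. All loads will remain at most 1. Let $X^*\subseteq X$ and $Z^*\subseteq Z$ be the points whose current load is less than 1.

Suppose some real $g$ supported on $Z^*$ has $\|g\|=1$ and $\|1_{X^*}Tg\|>\eta$. Put
$$
f=\frac{1_{X^*}Tg}{\|1_{X^*}Tg\|},
$$
so that $\|f\|=1$ and $B(f,g)>\eta$. Choose the next pair to be $(f_j,g_j)=(c_jf,c_jg)$, with $c_j>0$ as large as the load constraints allow. At least one new point reaches load 1. The process therefore stops after a finite number $J$ of steps.

If $J=0$, nothing has been removed. Otherwise, apply Lemma 7 with $H=\mathbb R^J$ to $(f_1,\dots,f_J)$ and $(g_1,\dots,g_J)$, identifying $H^\sharp$ with $(\mathbb R^\sharp)^J$. We obtain
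$$
\eta\sum_jc_j^2\le\sum_jB(f_j,g_j)\le38^d2^{-56d}.
$$
Consequently,
$$
\sum_jc_j^2\le2\Big(\frac{38\sqrt2}{128}\Big)^d\le2^{1-d}.
$$
The mean load on each side is $\sum_jc_j^2$. Thus $\mu(X\setminus X^*)$ and $\nu(Z\setminus Z^*)$ are both at most $2^{1-d}$.

At termination, $\|1_{X^*}Tg\|\le\eta\|g\|$ for every real $g$ supported on $Z^*$. By Lemma 6, inequality (4) holds on $X^*\times Z^*$ with constant $\varepsilon/2$.

Repeat the argument with the roles of $(\mu,X)$ and $(\nu,Z)$ exchanged. This gives a subrectangle on which (5) holds with constant $\varepsilon/2$, again at a loss of at most $2^{1-d}$ on each side. Intersect the two subrectangles. ∎

### 2.4 The circuit lower bound

*Proof of Theorem 3.* Suppose $C$ has at most $2^{d-4}$ gates. For a node $v$ computing the function $C_v$, put
$$
X_v=\{x\in\mathcal X:C_v(x)=1\},\qquad
Z_v=\{z\in\mathcal Z:C_v([N]\setminus z)=0\}.
$$
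We process the nodes in topological order. We maintain growing sets $D\subseteq\mathcal X$ and $D'\subseteq\mathcal Z$, initially empty, such that every processed node satisfies
$$
\kappa(X_v\setminus D,\ Z_v\setminus D')\le\varepsilon/2. \tag{11}
$$
Enlarging $D$ or $D'$ preserves (11).

Constants satisfy (11) because one side is empty. Input variables satisfy it by Lemma 5(b), since $\rho^{d/2}\le\varepsilon/2$.

For $v=u\vee w$, we have $X_v=X_u\cup X_w$ and $Z_v=Z_u\cap Z_w$. For $v=u\wedge w$, the union and intersection are exchanged. In either case, Lemma 5(a) gives
$$
\kappa(X_v\setminus D,\ Z_v\setminus D')\le\varepsilon .
$$
Lemma 8 restores (11) after adding measure at most $2^{2-d}$ to each of $D$ and $D'$.

At the end, $\mu(D)\le1/4$ and $\nu(D')\le1/4$. Both sides of the remaining output rectangle thus have measure at least $1/4$. By Lemma 5(c), its norm is at least $1/4-\sqrt\rho>\varepsilon$. This contradicts (11). ∎

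## 3. An explicit hard function

We use the parity-check matrices of Sipser and Spielman's expander codes [17]. The short argument is included to fix the parameters.

**Lemma 9.** For every $\delta>0$ there are constants $K,\alpha>0$ with the following property. For all large $N$, one can construct in polynomial time an integer $m\le\delta N$ and sets $S_1,\dots,S_N\subseteq[m]$ of size at most $K$, such that any at most $\alpha N$ of their incidence vectors are linearly independent over $\mathbb F_2$.

*Proof.* Fix a small $\zeta>0$. There are arbitrarily large constants $\Delta$ for which explicit $\Delta$-regular bipartite multigraphs with second singular value at most $\zeta\Delta$ exist with $n$ vertices per side, for every square $n$. One may take double covers of powers of the Margulis–Gabber–Galil expanders [9].

By the Gilbert–Varshamov bound, there is a binary $h\times\Delta$ matrix in which any at most $2\zeta\Delta$ columns are independent, with $h\le H_2(2\zeta)\Delta+1$. Here $H_2$ is the binary entropy function. Choose the constants so that $h\le\delta\Delta/4$.

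Give each vertex $h$ coordinates, and assign the columns of this matrix bijectively to its incident edges. The vector of an edge consists of its two assigned columns, placed in the coordinates of its two endpoints. This gives $N'=\Delta n$ vectors of weight at most $2h$, in dimension $m=2hn\le\delta N'/2$.

Suppose the vectors of a nonempty edge set $E$ sum to zero. Let $U,U'$ be the sets of vertices it touches on the two sides, and put $w=\sqrt{|U||U'|}$. Every touched vertex meets more than $2\zeta\Delta$ edges of $E$. Combining this with the expander mixing lemma gives
$$
2\zeta\Delta w\le|E|\le\Delta w^2/n+\zeta\Delta w .
$$
Hence $w\ge\zeta n$ and $|E|\ge2\zeta^2N'$. Choose $n$ with $N\le N'\le2N$, keep $N$ of the vectors, and take $\alpha=\zeta^2$. ∎

Fix $\Sigma=\mathbb F_2^{338}$ and $p=1/|\Sigma|$. Apply Lemma 9 with $\delta=p^2/676$. For $s\in\Sigma^m$, put
$$
c_i(s)=\sum_{j\in S_i}s_j .
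$$
Define the *list recovery function* on sets $I\subseteq[N]\times\Sigma$ by
$$
\mathrm{LR}_N(I)=1\iff\exists s\in\Sigma^m\ \forall i\in[N]:\ (i,c_i(s))\in I .
$$
This function is monotone and has $|\Sigma|N=\Theta(N)$ inputs. The family belongs to NP.

*Proof of Theorem 2.* For $e\in\Sigma^N$, let
$$
x_e(s)=\{i\in[N]:c_i(s)=e_i\}.
$$
For uniform $s$, any at most $\alpha N$ of the values $c_i(s)$ are independent and uniform. Thus, for every fixed $e$, the set $x_e(s)$ is $(10d,p)$-independent with $d=\lfloor\alpha N/10\rfloor$.

Choose $e,e'\in\Sigma^N$ independently and uniformly. For fixed $s,s'$, the sets $x_e(s)$ and $x_{e'}(s')$ are disjoint with probability $(1-p^2)^N$. Moreover,
$$
|\Sigma|^{2m}(1-p^2)^N\le2^{p^2N}\exp(-p^2N)<1 .
$$
We can therefore fix $e,e'$ such that
$$
x_e(s)\cap x_{e'}(s')\ne\varnothing\qquad\text{for all }s,s'. \tag{12}
$$

Take a monotone circuit for $\mathrm{LR}_N$, and set every input $(i,c)$ with $c\ne e_i$ to 1. Identify the remaining inputs with $[N]$. The restricted circuit accepts a set exactly when that set contains some $x_e(s)$.

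In particular, it accepts every $x_e(s)$. By (12), it rejects the complement of every $x_{e'}(s')$. By Theorem 3, it has more than $2^{d-4}=2^{\Omega(N)}$ gates. ∎

The vectors $e,e'$ occur only in the analysis. The function $\mathrm{LR}_N$ does not depend on them.

## 4. The tautologies

We write $\vdash$ for intuitionistic consequence. Implication associates to the right. For a finite list $\Gamma=(\psi_1,\dots,\psi_k)$, the expression $\Gamma\to\psi$ means $\psi_1\to\dots\to\psi_k\to\psi$. Finite sets are listed in any fixed order.

List the nodes of an $\mathrm{NM}_\to$-derivation in topological order. We obtain formulas $\varphi_1,\dots,\varphi_t$ with sets of open assumptions $A_1,\dots,A_t$, where each line has one of three forms [12, Section 2].

- *Assumption:* $A_k=\{\varphi_k\}$.
- *Introduction:* $\varphi_k=(\psi\to\varphi_i)$ and $A_k=A_i\setminus\{\psi\}$, with $i<k$.
- *Elimination:* $\varphi_j=(\varphi_i\to\varphi_k)$ and $A_k=A_i\cup A_j$, with $i,j<k$.

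The derivation is a proof of $\varphi_t$ if $A_t=\varnothing$. By induction, $A_k\vdash\varphi_k$ for every $k$.

### 4.1 Interpolation

Let $U$ be a finite set, and take distinct variables $u$ and $y_a,y'_a$ for $a\in U$. For $I\subseteq U$, write $\bar I=U\setminus I$ and $y_I=\{y_a:a\in I\}$, and similarly $y'_I$.

Let $\alpha_0,\alpha_1$ be implicational formulas not containing $u$. Assume that $\alpha_0$ contains no $y'_a$ and that $\alpha_1$ contains no $y_a$. Put
$$
\Theta=\{(y_a\to u)\to(y'_a\to u)\to u:\ a\in U\}\cup\{\alpha_0\to u,\ \alpha_1\to u\}.
$$

Part (b) of the next lemma is what the proof of [12, Theorem 3.11] establishes. We repeat the argument because we need its conclusion in terms of intuitionistic provability.

**Lemma 10.**

(a) Suppose that for every $I\subseteq U$, either $y_I\vdash\alpha_0$ or $y'_{\bar I}\vdash\alpha_1$. Then $\vdash\Theta\to u$.

(b) If $\Theta\to u$ has an $\mathrm{NM}_\to$-proof with $t$ lines, there is a monotone circuit $C$ with $O(t^3)$ gates such that, for all $I\subseteq U$,
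$$
C(I)=1\ \Longrightarrow\ y_I\vdash\alpha_0,\qquad
C(I)=0\ \Longrightarrow\ y'_{\bar I}\vdash\alpha_1 .
$$

*Proof.* (a) For every $I$, we have $\Theta,y_I,y'_{\bar I}\vdash u$. If $\Theta,\Gamma,y_a\vdash u$ and $\Theta,\Gamma,y'_a\vdash u$, then the deduction theorem and the member of $\Theta$ indexed by $a$ give $\Theta,\Gamma\vdash u$. Eliminate the indices $a$ one at a time.

(b) For a set $Q$ of formulas, let $\mathrm{cl}(Q)$ be its least superset closed under the $t$ rules "if all of $A_k$ is present, add $\varphi_k$". Every member of $\mathrm{cl}(Q)$ is a consequence of $Q$. Define
$$
C(I)=1\iff\alpha_0\in\mathrm{cl}(\Theta\cup y_I\cup y'_U).
$$
The rules involve only the formulas $\varphi_1,\dots,\varphi_t$. The closure is reached in $t$ rounds, each computable with $O(t^2)$ monotone gates. Thus $C$ has a monotone circuit with $O(t^3)$ gates.

If $C(I)=1$, then $\Theta,y_I,y'_U\vdash\alpha_0$. Substitute a tautology for $u$ and for every $y'_a$. All members of $\Theta$ become tautologies, and we obtain $y_I\vdash\alpha_0$.

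Now suppose $C(I)=0$, and put $Q=\mathrm{cl}(\Theta\cup y_I\cup y'_{\bar I})$. We use a version of Kleene's slash. Define *slashed* formulas recursively, calling a formula *good* if it is slashed and belongs to $Q$:

- A variable is slashed if and only if it is not $u$.
- An implication $\psi\to\omega$ is slashed if and only if $\psi$ is not good or $\omega$ is slashed.

We claim that if all members of $A_k$ are good, then $\varphi_k$ is good. Membership in $Q$ follows from closure. We prove that $\varphi_k$ is slashed by induction on $k$.

The case of an assumption is immediate. In an elimination, both premises are good, so the conclusion is slashed. In an introduction with $\varphi_k=(\psi\to\varphi_i)$, suppose $\psi$ is good. Then all members of $A_i$ are good, so $\varphi_i$ is slashed. This proves the claim.

It follows that $\Theta\to u$ is slashed. Since $u$ is not slashed and $\Theta\subseteq Q$, some member of $\Theta$ is not slashed.

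For each $a\in U$, one of $y_a,y'_a$ is good. Hence one of $y_a\to u$ and $y'_a\to u$ is not slashed, and the member of $\Theta$ indexed by $a$ is slashed. Therefore some $\alpha_j\to u$ is not slashed, which implies $\alpha_j\in Q$.

Since $C(I)=0$ and closure is monotone, $\alpha_0\notin Q$. So $\Theta,y_I,y'_{\bar I}\vdash\alpha_1$. Substituting a tautology for $u$ and for every $y_a$ gives $y'_{\bar I}\vdash\alpha_1$. ∎

**Other proof systems.** As observed in [12, Section 4], part (b) also holds for dag-like natural deduction in the full language. There, $A_k$ is the union of the assumption sets of the premises, each with its discharged formula removed. Declare a conjunction slashed when both conjuncts are slashed, a disjunction slashed when some disjunct is good, and $\bot$ not slashed.

The induction extends directly to the conjunction rules and to $\vee$-introduction. The case of $\bot$-elimination is vacuous. For $\vee$-elimination, some disjunct is good, and we apply the induction hypothesis to the corresponding side premise.

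An intuitionistic Frege system has finitely many schematic axioms and derivable rules. Each Frege step is therefore simulated by $O(1)$ natural deduction lines. An extended Frege proof with $t$ lines becomes a Frege proof with $O(t)$ lines when its extension variables are replaced by their definitions. Hence Lemma 10(b) holds for these systems too.

### 4.2 Linear-size formulas for list recovery

Take $U=[N]\times\Sigma$. Introduce new propositional variables $q_{j,c},r_{j,c}$ for $j\in[m]$ and $c\in\Sigma$, together with $h_1,\dots,h_N$, $w_0,\dots,w_m$ and $v$.

For a local assignment $\lambda\in\Sigma^{S_i}$, write
$$
\sigma(\lambda)=\sum_{j\in S_i}\lambda_j,\qquad
q_\lambda=(q_{j,\lambda_j})_{j\in S_i},\qquad
r_\lambda=(r_{j,\lambda_j})_{j\in S_i}.
$$

Let $\Gamma_0$ consist of the formulas
$$
\begin{aligned}
&(q_{j,c}\to w_j)\to w_{j-1} &&(j\in[m],\ c\in\Sigma),\\
&q_\lambda\to y_{i,\sigma(\lambda)}\to h_i &&(i\in[N],\ \lambda\in\Sigma^{S_i}),\\
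&h_1\to\dots\to h_N\to w_m .
\end{aligned}
$$
Let $\Gamma_1$ consist of the formulas
$$
\begin{aligned}
&(r_{j,c}\to v)_{c\in\Sigma}\to v &&(j\in[m]),\\
&r_\lambda\to y'_{i,\sigma(\lambda)}\to v &&(i\in[N],\ \lambda\in\Sigma^{S_i}).
\end{aligned}
$$
With $\Theta$ as in Section 4.1, define
$$
\alpha_0=(\Gamma_0\to w_0),\qquad
\alpha_1=(\Gamma_1\to v),\qquad
\tau_N=(\Theta\to u).
$$
Both $|\Sigma|$ and the sizes $|S_i|$ are bounded by constants, and $m\le N$. Hence $|\tau_N|=\Theta(N)$, and $\tau_N$ is constructible in polynomial time.

**Lemma 11.** For every $I\subseteq U$,
$$
y_I\vdash\alpha_0\iff\mathrm{LR}_N(I)=1,\qquad
y'_{\bar I}\vdash\alpha_1\iff\mathrm{LR}_N(I)=0 .
$$

*Proof.* **Case 1: $\mathrm{LR}_N(I)=1$.** Let $s$ be a witness. We show by downward induction on $j$ that
$$
y_I,\Gamma_0,q_{1,s_1},\dots,q_{j,s_j}\vdash w_j .
$$
For $j=m$, derive every $h_i$ and then $w_m$. To pass from $j$ to $j-1$, discharge $q_{j,s_j}$ and use $(q_{j,s_j}\to w_j)\to w_{j-1}$. The case $j=0$ gives $y_I\vdash\alpha_0$.

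Next, consider the classical assignment in which exactly the variables in $y'_{\bar I}$ and the variables $r_{j,s_j}$ are true. It satisfies the first group of $\Gamma_1$, because $r_{j,s_j}\to v$ is false. It satisfies the second group, because $(i,c_i(s))\in I$ for every $i$. It falsifies $v$. Hence $y'_{\bar I}\nvdash\alpha_1$.

**Case 2: $\mathrm{LR}_N(I)=0$.** For every $s\in\Sigma^m$, some pair $(i,c_i(s))$ lies in $\bar I$. Thus
$$
y'_{\bar I},\Gamma_1,r_{1,s_1},\dots,r_{m,s_m}\vdash v
\qquad\text{for all }s .
$$
For $j=m,\dots,1$ in turn, discharge $r_{j,c}$ for each $c\in\Sigma$ and apply the $j$th formula in the first group of $\Gamma_1$. This gives $y'_{\bar I}\vdash\alpha_1$.

To show $y_I\nvdash\alpha_0$, we construct a Kripke model. Its worlds are the sequences $s$ over $\Sigma$ of length $|s|\le m$, ordered by extension. A world $s$ forces

- $y_a$ if and only if $a\in I$;
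- $q_{j,c}$ if and only if $j\le|s|$ and $s_j=c$;
- $h_i$ if and only if $S_i\subseteq\{1,\dots,|s|\}$ and $(i,\sum_{j\in S_i}s_j)\in I$;
- $w_j$ if and only if $|s|>j$.

These conditions persist under extension. We check that every world forces $\Gamma_0$.

A world not forcing $w_{j-1}$ has length less than $j$. It has an extension of length $j$ ending in $c$, and this extension forces $q_{j,c}$ but not $w_j$. So the first group holds. The second group holds by the definition of forcing for $h_i$. The last formula holds because no world forces all the $h_i$: any extension of such a world to length $m$ would witness $\mathrm{LR}_N(I)=1$.

The empty sequence forces $y_I$ and $\Gamma_0$, but not $w_0$. Hence $y_I\nvdash\alpha_0$. ∎

### 4.3 Proof of Theorem 1

By Lemmas 10(a) and 11, $\tau_N$ is an intuitionistic tautology.

Suppose it has a proof with $t$ lines in any of the stated systems. By Lemmas 10(b) and 11, a monotone circuit with $O(t^3)$ gates computes $\mathrm{LR}_N$. The lower bound of Section 3 then gives
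$$
t\ge2^{\Omega(N)}=2^{\Omega(|\tau_N|)}.
$$

For the standard upper bound, let $\varphi$ be an intuitionistic implicational tautology of size $n$. By normalization [15], it has a natural deduction proof containing only subformulas of $\varphi$. Whenever two lines have the same pair $(A_k,\varphi_k)$, keep the earlier line and redirect to it all uses of the later one. This changes no other assumption set. There are at most $n2^n$ distinct pairs, so after discarding unused lines we have a proof with at most $n2^n$ lines. ∎
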